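\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainprp}[mainthm]{Proposition}
\newtheorem{mainconj}[mainthm]{Conjecture}
\newtheorem*{extthm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lem}[prp]{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\np}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\lk}{lk}

\title{Knotting of large-charge minimizers in the Faddeev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
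We study minimizers of the Faddeev energy among maps from $\R^3$ to $\Sp^2$ with Hopf charge $Q$. Faddeev and Niemi predicted that these solitons form knots, but the known existence results give no information on the knot type. We prove that a configuration made of unknotted and unlinked tubes, however twisted or coiled, has energy at least $c|Q|/\log(2+|Q|)$, whereas the minimal energy is of order $|Q|^{3/4}$. Minimizers of large charge, which exist for infinitely many $Q$, are therefore never unknotted. Moreover, any link that carries such a minimizer contains a sublink of signature $-Q/2+O(|Q|^{3/4}\log|Q|)$. No regularity or symmetry is assumed. The proof compares energy-per-charge ratios, by means of a general inequality between charge, signature and energy.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the shape of the solitons of the Faddeev model, that is, of the solutions to
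\begin{equation}\label{minpb}
e(Q)=\inf\big\{E(u):u\in X,\ H(u)=Q\big\},\qquad
E(u)=\int_{\R^3}|\nabla u|^2+|u^*\omega|^2\,dx .
\end{equation}
Here $\omega$ is the area form of $\Sp^2$, and $X$ is the set of maps $u\in H^1_{\rm loc}(\R^3;\Sp^2)$ with $E(u)<\infty$ and $u-\np\in L^6$, where $\np=(0,0,1)$. The Hopf invariant, or \textsl{charge}, is
\[
H(u)=\int_{\R^3}\alpha\wedge d\alpha,\qquad\text{where }\alpha\in L^2,\quad d\alpha=\frac{u^*\omega}{4\pi}.
\]
For a smooth map, $H(u)$ is the linking number of two regular fibres. The fibre $u^{-1}(-\np)$ is called the \textsl{position curve}, and one pictures the soliton as a system of tubes around it.

The charge does not determine the knot type of this curve. A round ring whose fibres twist $Q$ times around each other has charge $Q$, and so does a suitably twisted tube around any knot. Which one is preferred is a question about the energy. We begin with what is known.

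\begin{itemize}[leftmargin=*]
\item Vakulenko and Kapitanski \cite{VK} proved that $e(Q)\ge c|Q|^{3/4}$.
\item Lin and Yang \cite{LY04,LY07} proved that $e(Q)\le C|Q|^{3/4}$, and that \eqref{minpb} has a minimizer for infinitely many $Q$. Their solitons are ``knotted'' in the sense that $H(u)\ne0$. The sublinear bound rules out splitting into many distant solitons of small charge. It does not rule out one long unknotted tube.
\item Numerical minimizers are unknotted rings for $1\le Q\le4$, links for $Q=5,6$, a trefoil for $Q=7$, and various knots and links at higher charges \cite{BS,HS,Sut}.
\item Recent rigorous results concern the minimality of the Hopf map when the domain is $\Sp^3$ \cite{GLZ,WZ}, and existence in a related model of frustrated magnets \cite{BM}.
\end{itemize}

The prediction that made the model famous goes back to Faddeev and Niemi \cite{FN} and was supported by Battye and Sutcliffe \cite{BS}. To our knowledge, even the following qualitative form of it has remained open.

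\begin{mainconj}\label{conj}
Minimizers of \eqref{minpb} with large charge are not unknotted.
\end{mainconj}

Minimizers are not known to be smooth, so we need a notion of knot type that applies to every map in $X$. We ask only that tubes separate the two polar caps of the target.

\begin{dfn}
Let $\tau\in(0,1)$. A map $u\in X$ is \textsl{$\tau$-tubular} if there are a compact set $T\subset\R^3$, whose boundary $\Sigma$ is a finite union of disjoint smooth tori, and a neighbourhood $U$ of $\Sigma$ such that
\begin{equation}\label{tub}
u_3\le\tau\ \text{ a.e. in }T\cup U,\qquad u_3\ge-\tau\ \text{ a.e. in }(\R^3\sm T)\cup U .
\end{equation}
In $U$ the phase $\theta=\arg(u_1+iu_2)$ is an $H^1$ map into the circle, so it defines a class in $H^1(\Sigma;\Z)$. On each torus, the Poincar\'e dual of this class is represented by a possibly empty family of parallel, coherently oriented, essential simple closed curves, unique up to isotopy. We say that the oriented link $K$ formed by all these curves \textsl{carries} $u$. The map $u$ is \textsl{$\tau$-unknotted} if it is carried by an unlink.
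\end{dfn}

If $T$ consists of solid tori and the phase winds once around each meridian, then $K$ is isotopic to the union of their cores. If $u$ is smooth, tends to $\np$ at infinity, and has no critical value in the cap $\{y_3\le-s\}$, then for $s<\tau<1$ it is $\tau$-tubular and carried by its position curve. The definition puts no restriction on the length, thickness, twisting or coiling of the tubes.

Our first result proves Conjecture~\ref{conj} in this sense.

\begin{mainthm}[Minimizers are not unknotted]\label{thm1}
Let $\tau\in(0,1)$. There is $c_\tau>0$ such that every $\tau$-unknotted map of charge $Q$ satisfies
\begin{equation}\label{linear}
E(u)\ge c_\tau\frac{|Q|}{\log(2+|Q|)} .
\end{equation}
In particular, there is $Q_\tau$ such that no minimizer of \eqref{minpb} with $|Q|\ge Q_\tau$ is $\tau$-unknotted. Minimizers exist for infinitely many such $Q$.
\end{mainthm}

The bound \eqref{linear} is sharp up to the logarithm, as one sees by juxtaposing $|Q|$ copies of a ring of charge $\pm1$. We can also say how knotted a minimizer has to be. Let $\sigma$ denote the signature of oriented links, normalized so that the right-handed trefoil has signature $-2$.

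\begin{mainthm}[Complexity of the link]\label{thm2}
Let $u$ be a $\tau$-tubular minimizer of \eqref{minpb} with $|Q|\ge2$, carried by a link $K$. Then $K$ has a sublink $K'$ with
\[
\Big|\sigma(K')+\frac Q2\Big|\le C_\tau|Q|^{3/4}\log|Q| .
\]
In particular, the crossing number of $K$ is at least $|Q|/2-C_\tau|Q|^{3/4}\log|Q|$.
\end{mainthm}

Let us state what these theorems do not give. We do not prove that minimizers are tubular. We prove that they cannot be unknotted, and that they are heavily knotted whenever they are tubular. The link $K$ may have several components, each of which may be trivial, as happens in simulations. Finally, $Q_\tau$ is not explicit and depends on $\tau$, so the trefoil at $Q=7$ is out of reach.
\medskip

We now describe the proof. Its scheme is borrowed from Bronsard, Merlet and Pegon \cite{BMP}, who obtain non-spherical minimizers in screened liquid drop models. They compute the best energy-per-mass ratio within a class of simple shapes, beat it with a long cylinder, and use generalized minimizers to deduce that some true minimizer lies outside the class. Here mass becomes charge, balls become unknotted maps, and the cylinder becomes the competitor of Lin and Yang. Set
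\[
\rho(Q)=\frac{e(Q)}{|Q|},\qquad
\rho^{\rm unk}_\tau(Q)=\inf\Big\{\frac{E(u)}{|Q|}: u\text{ is $\tau$-unknotted},\ H(u)=Q\Big\}.
\]
We know that $\rho(Q)\le C|Q|^{-1/4}$, and we want to show that $\rho^{\rm unk}_\tau(Q)$ is larger. Unlike the ratio of balls, it cannot be computed, since unknotted maps form an infinite-dimensional class. The required lower bound comes from the following inequality, which holds without any minimality.

\begin{mainprp}\label{key}
Let $u\in X$ be $\tau$-tubular and carried by $K$. Then $K$ has a (possibly empty) sublink $K'$ such that
\[
\big|H(u)+2\sigma(K')\big|\le C_\tau\,\big(2+E(u)\big)\log\big(2+E(u)\big).
\]
\end{mainprp}

Thus any charge in excess of the energy must be stored in the signature. To prove this, we restrict $u$ to the faces of a cubical grid adapted to its energy and discard all the topology inside the cubes. This leaves the charge unchanged and produces a link $L_-$ of controlled combinatorial complexity. The Gordon--Litherland formula \cite{GL} relates the charge to $\sigma(L_-)$. A cobordism of controlled complexity then joins $L_-$ to a sublink of $K$.

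Several of these ideas have antecedents. Gambaudo and Ghys \cite{GG} showed that the asymptotic signature of the orbits of an ergodic volume-preserving flow is proportional to its helicity. Davies, Juh\'asz, Lackenby and Toma\v{s}ev \cite{DJLT} compared the signature of a hyperbolic knot with its natural slope by applying the Gordon--Litherland formula to a surface built from a triangulation, and Lemma~\ref{lem:GL} is a variant of their argument. Our cut-and-paste operations are those of Haken \cite{Hak} and Thurston \cite{Thu}. The bounds of Freedman and He \cite{FH} go in the opposite direction to ours: they show that knotting forces energy.

\subsection*{Outline of the paper}
In Section~\ref{S1} we recall generalized minimizers, deduce Theorems~\ref{thm1} and~\ref{thm2} from Proposition~\ref{key}, and approximate tubular maps by smooth ones. The other three sections prove Proposition~\ref{key}. The grid is built in Section~\ref{S2}, the simplified surfaces in Section~\ref{S3}, and the signatures are estimated in Section~\ref{S4}.

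\subsection*{Notation}
\begin{itemize}[leftmargin=*]
\item The constants $C$ depend only on $\tau$. We set $\tau'=(1+\tau)/2$.
\item For the map $u$ of Proposition~\ref{key} we write $Q=H(u)$, $\cE=2+E(u)$ and $N=\cE\log\cE$.
\item We view $\R^3$ as a subset of $\Sp^3$. Curves and surfaces are piecewise smooth.
\item For disjoint oriented links, $\lk$ is the total linking number. If a link $L$ lies on a surface $S$ or bounds it, $L^S$ is a copy of $L$ pushed off along $S$, with the same orientation.
\item $\chi$ is the Euler characteristic and $b_1$ the first Betti number. The empty link has signature $0$.
\end{itemize}

\section{Basic facts on the Faddeev model}\label{S1}

\subsection{Minimizers and generalized minimizers}

We use the following known results.

\begin{extthm}[\cite{VK,LY04,LY07}]
There is a universal constant $C_0$ such that
\begin{equation}\label{growth}
C_0^{-1}|Q|^{3/4}\le e(Q)\le C_0|Q|^{3/4}\qquad\text{for all }Q\in\Z .
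\end{equation}
Moreover, for each $Q\ne0$ there are minimizers $u^1,\dots,u^k$ of \eqref{minpb}, with nonzero charges $Q_1,\dots,Q_k$, such that $\sum_iQ_i=Q$ and $\sum_iE(u^i)\le e(Q)$.
\end{extthm}

We call $(u^1,\dots,u^k)$ a \textsl{generalized minimizer} of charge $Q$.

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}, assuming Proposition~\ref{key}]
Every sublink of an unlink has signature zero. So a $\tau$-unknotted map of charge $Q\ne0$ satisfies $|Q|\le C\cE\log\cE$. Since also $E(u)\ge C_0^{-1}$, this gives \eqref{linear}. By \eqref{growth}, for $|Q|$ large,
\[
\rho(Q)\le C_0|Q|^{-1/4}<\frac{c_\tau}{\log(2+|Q|)}\le\rho^{\rm unk}_\tau(Q).
\]
Hence no minimizer of such a charge is $\tau$-unknotted.

Next take a generalized minimizer of charge $Q$. As $\sum_i|Q_i|\ge|Q|$, one of its components has $\rho(Q_i)\le\rho(Q)$. By \eqref{growth} this forces $|Q_i|\ge C_0^{-8}|Q|$. Thus true minimizers of arbitrarily large charge exist, and Theorem~\ref{thm1} is proved.

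The estimate of Theorem~\ref{thm2} follows from Proposition~\ref{key} and \eqref{growth}. For the last assertion, note that $|\sigma(K')|$ is at most the crossing number of $K'$, which is at most that of $K$.
\end{proof}

\subsection{Smooth approximation of tubular maps}

From now on, $u$, $T$, $\Sigma$ and $K$ are fixed as in Proposition~\ref{key}.

\begin{lem}\label{lem:approx}
There are smooth maps $u_j:\R^3\to\Sp^2$, each equal to $\np$ outside a compact set, such that
\[
\|\nabla u_j-\nabla u\|_{L^2}+\|u_j-u\|_{L^6}\to0 .
\]
They satisfy \eqref{tub} with the same $T$ and a fixed smaller $U$, and their phases define the same class on $\Sigma$ as that of $u$.
\end{lem}

\begin{proof}
We may assume that $U$ is a collar of $\Sigma$. There we can write $e^{i\theta}=we^{i\psi}$ with $w$ smooth and circle-valued and $\psi\in H^1(U;\R)$. Indeed, the closed form $d\theta$ has periods in $2\pi\Z$, as follows from local lifting of $H^1$ maps into the circle \cite{BZ}. We mollify $\psi$ and $u_3$, and interpolate with the original functions using a cutoff supported in $U$. This makes the map smooth near $\Sigma$ and preserves both the phase class and the bound $|u_3|\le\tau$.

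In $T$, the stereographic coordinate from $\np$ takes values in a closed disc, which is convex. We mollify this coordinate, using a cutoff that vanishes on a smaller collar and equals one wherever the map is not yet smooth. Outside $T$ we do the same with the stereographic coordinate from $-\np$. That coordinate lies in $L^6$ and has gradient in $L^2$, so it can also be cut off at infinity. Each operation preserves \eqref{tub} and is arbitrarily small in the stated norms.
\end{proof}

Fix smooth $2$-forms $\omega_\pm$ on $\Sp^2$ of integral one, supported in the caps $\{\pm y_3>\tau\}$. Write $\omega_\pm=\omega/4\pi+d\beta_\pm$. Then $\alpha_+=\alpha+u^*\beta_+\in L^2$ is a primitive of $u^*\omega_+$. Since $3$-forms on $\Sp^2$ vanish, an integration by parts gives
\begin{equation}\label{Hpm}
H(u)=\int_{\R^3}\alpha_+\wedge u^*\omega_- .
\end{equation}
Let $a_\delta$ be the mollification of $\alpha_+$ by a radial kernel at scale $\delta$. By \eqref{tub}, it is closed near $T$ when $\delta$ is small.

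\begin{lem}\label{lem:link}
For $j$ large we have $H(u_j)=Q$. Moreover, for $j$ large and $\delta$ small,
\begin{equation}\label{period}
\int_\gamma a_\delta=\lk\big(\gamma,u_j^{-1}(q)\big)
\end{equation}
for every closed curve $\gamma\subset T$ and every regular value $q$ of $u_j$ with $\tau<q_3<1$.
\end{lem}

\begin{proof}
Note that $u_j^*\omega_\pm\to u^*\omega_\pm$ in $L^1$. Let $b_\gamma$ be the Biot--Savart $1$-form of $\gamma$. It is bounded and harmonic at positive distance from $T$, where $u^*\omega_+$ and $u_j^*\omega_+$ are supported. Therefore
\[
\int_\gamma a_\delta=\int_{\R^3}u^*\omega_+\wedge b_\gamma,\qquad
\lk\big(\gamma,u_j^{-1}(q)\big)=\int_{\R^3}u_j^*\omega_+\wedge b_\gamma .
\]
The second identity follows from the coarea formula, because the linking number does not depend on $q$ in the cap. So the integers on the right of \eqref{period} converge to the left side. Both sides depend only on the class of $\gamma$ in the finitely generated group $H_1(T;\Z)$. This proves \eqref{period} for large $j$.

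The fibres of $u_j$ over the southern cap lie in $T$. By \eqref{period} and the coarea formula,
\[
H(u_j)=\int_{\R^3} a_\delta\wedge u_j^*\omega_- .
\]
We let $j\to\infty$ and then $\delta\to0$. By \eqref{Hpm}, the integers $H(u_j)$ converge to $Q$.
\end{proof}

\section{A grid adapted to the energy}\label{S2}

\subsection{Construction of the grid}

Let $\eps>0$ be a small constant, fixed below in terms of $\tau$. Let $R=A\cE$, with $A$ large in terms of $\eps$. Given $z\in[0,R)^3$, we tile $\R^3$ by the closed cubes of the lattice $z+R\Z^3$, which we call \textsl{coarse}. A dyadic subcube $c$ of side $r$ is \textsl{bad} if
\[
\int_c|u^*\omega|^{3/2}+r\int_{\partial c}|u^*\omega|^{3/2}>\eps .
\]
Here we use a fixed Borel representative of $|u^*\omega|$. Starting with the coarse cubes, we repeatedly split each bad cube into eight. Let $\cD$ be the resulting family of cubes. Those that are not coarse are called \textsl{fine}.

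\begin{lem}\label{lem:grid}
For a set of $z$ of positive measure, the subdivision stops after finitely many steps and:
\begin{enumerate}[(i)]
\item at most $C\cE$ coarse cubes are bad, and $\cD$ contains at most $CN$ fine cubes;
\item the integral of $|\nabla u|$ over the edges of the fine cubes is at most $CN$;
\item the integral of $|u-\np|^3|\nabla u|$ over the edges of the coarse cubes is at most $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $z$ uniformly at random, and let $n_r$ be the number of bad dyadic cubes of side $r$. Since $|u^*\omega|\le|\nabla u|^2$, we have $\int|u^*\omega|^{3/2}\le\int|\nabla u||u^*\omega|\le\cE$. Fubini's theorem then gives $\Ex\,n_r\le7\cE/\eps$. By H\"older's inequality, a bad cube also satisfies
\[
r\int_c|u^*\omega|^2+r^2\int_{\partial c}|u^*\omega|^2\ge\eps^{4/3}/C .
\]
Altogether,
\begin{equation}\label{nr}
\Ex\,n_r\le C\cE\min(1,r).
\end{equation}
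In particular there is $r_0=1/(C\cE)$ such that, with probability at least $9/10$, no cube of side less than $r_0$ is bad. There are at most $C\log\cE$ dyadic scales between $r_0$ and $R$, so the expected number of bad cubes at these scales is at most $CN$.

The edges of the children of the bad cubes of side $r$ have total length at most $Crn_r$. They lie on the lines of the grid of side $r/2$, and the integral of $|\nabla u|^2$ over these lines has expectation at most $12\cE/r^2$. By the Cauchy--Schwarz inequality and \eqref{nr}, the integral of $|\nabla u|$ over these edges has expectation at most
\[
C\,(r\,\Ex\,n_r)^{1/2}(\cE/r^2)^{1/2}\le C\cE .
\]
The sum over $r_0\le r\le R$ is at most $CN$.

Finally, by Sobolev's inequality, the integral in (iii) has expectation at most
\[
3R^{-2}\|u-\np\|_{L^6}^3\|\nabla u\|_{L^2}\le C/A^2 .
\]
We take $A$ large and conclude with Markov's inequality.
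\end{proof}

We regard $\cD$ as a cell complex. Its $3$-cells are the cubes, its $2$-cells are the squares along which two cubes meet, and its vertices are the corners of the cubes. Its $1$-cells are the segments into which the vertices divide the edges of the cubes. Each $1$-cell lies in at most four $2$-cells. We write $Y^1$ and $Y^2$ for the $1$- and $2$-skeleta.

\subsection{Cubes carry no charge}

\begin{prp}\label{prp:model}
If $\eps$ is small enough, there are a grid $\cD$ satisfying Lemma~\ref{lem:grid}(i) and transverse to $\Sigma$, and a map $v$ of the sequence $(u_j)$, such that $H(v)=Q$ and:
\begin{enumerate}[(i)]
\item $v_3>\tau'$ on the edges of the coarse cubes, and the integral of $|\nabla v|$ over the edges of the fine cubes is at most $CN$;
\item $\int_{\partial c}|v^*\omega|\le3\eps^{2/3}$ for every $c\in\cD$;
\item for every $c\in\cD$ there are regular values $p_c,q_c\notin v(\partial c)$, with $(p_c)_3<-\tau'$ and $\tau'<(q_c)_3<1$, such that
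\[
\lk\big(v^{-1}(p_c)\cap c,\ v^{-1}(q_c)\cap c\big)=0 .
\]
\end{enumerate}
\end{prp}

\begin{proof}
Pass to a subsequence along which $\int|\nabla u_j-\nabla u|^2+|u_j-u|^6$ is summable. Then, for almost every $z$, the integral of this density over the planes and over the lines of each dyadic grid tends to zero. For almost every $z$, these planes and lines are also transverse to $\Sigma$, and the vertices miss $\Sigma$. We fix such a $z$ satisfying Lemma~\ref{lem:grid} and take $v=u_j$ with $j$ large.

On each coarse line, $\sup|v-\np|^4\le4\int|v-\np|^3|\nabla v|\le8\eps$. Together with Lemma~\ref{lem:grid}(ii), this gives (i). No cube of $\cD$ is bad, so H\"older's inequality gives $\int_{\partial c}|u^*\omega|\le2\eps^{2/3}$. Since $|u_j^*\omega|\to|u^*\omega|$ in $L^1(Y^2)$, we obtain (ii).

By (ii) and the area formula, $v(\partial c)$ covers less than half of each of the caps $\{\pm y_3>\tau'\}$ when $\eps$ is small. Choose any admissible $q_c$. Let $P$ be the set of regular values in $\{y_3<-\tau'\}\sm v(\partial c)$, so that $|P|\ge\pi(1-\tau')$. For $p\in P$, the set $\gamma_p=v^{-1}(p)\cap c$ is a link contained in $T$ and in the interior of $c$. If $c$ misses $T$, this link is empty and we are done.

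Only finitely many cubes meet $T$. We fix $\delta$ so small that $\|da_\delta\|_{L^{3/2}(c)}\le C\eps^{2/3}$ for each of them. We now use the scale-invariant Sobolev--Poincar\'e inequality for $1$-forms on a cube \cite{IL}:
\[
\inf_f\|a-df\|_{L^3(c)}\le C\|da\|_{L^{3/2}(c)} .
\]
It provides a function $f$, smooth on the closed cube, with $\|a_\delta-df\|_{L^3(c)}\le C\eps^{2/3}$. Neither $\delta$ nor $f$ depends on $j$. The components of $v^{-1}(q_c)$ outside $c$ do not link $\gamma_p$. By \eqref{period} and the coarea formula,
\[
\int_P\big|\lk\big(\gamma_p,v^{-1}(q_c)\cap c\big)\big|\,dp
=\int_P\Big|\int_{\gamma_p}(a_\delta-df)\Big|\,dp
\le\int_c|a_\delta-df|\,|v^*\omega| .
\]
As $j\to\infty$, the right side tends to $\int_c|a_\delta-df||u^*\omega|\le C\eps^{4/3}$. For $\eps$ small this is less than $|P|$. The linking number is an integer, so it vanishes for some $p_c\in P$.
\end{proof}

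\section{Surfaces of controlled complexity}\label{S3}

Let $F$ be a compact oriented surface with $\partial F=L_--L_+$ and no closed components. We say that a closed surface $Z$ is \textsl{adapted} to $F$ if the following hold.
\begin{itemize}[leftmargin=*]
\item $Z$ is a disjoint union of spheres and tori, transverse to $F$.
\item $Z$ bounds a compact region $W$ that contains $L_-$ in its interior and misses $L_+$.
\item On each torus of $Z$, represent the homology class of $F\cap Z$ by coherently oriented parallel essential curves. All these curves together are isotopic to a sublink of $K$, up to reversing all orientations.
\end{itemize}

\begin{prp}\label{prp:surfaces}
There is a compact oriented surface $F\subset\R^3$, with $\partial F=L_--L_+$ and no closed components, such that:
\begin{enumerate}[(i)]
\item $\chi(F)\ge-CN$, and $\partial F$ has at most $CN$ components;
\item some closed surface $Z$ is adapted to $F$;
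\item $L_-$ lies on a closed surface $S$ with $\lk(L_-,L_-^S)=Q$, and both $L_-$ and $S$ are subcomplexes of a triangulation of $\Sp^3$ with at most $CN$ tetrahedra.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\cD$ and $v$ be given by Proposition~\ref{prp:model}. In this proof $\theta$ denotes the phase of $v$. A coarse cube is \textsl{active} if it meets a bad coarse cube. There are at most $C\cE$ active cubes, and they contain at most $CN$ cubes of $\cD$. Let $Y^2_a$ be the part of $Y^2$ that lies in active cubes.
\medskip

\noindent\textit{Step 1. Choice of levels.}
For $t\in(\tau,\tau')$ set
\[
S_\pm=\{v_3=\pm t\},\qquad M=\{|v_3|\le t\}.
\]
Then $\Sigma$ lies in the interior of $M$, while $S_-\subset T$ and $S_+\cap T=\varnothing$. Let $p_\pm\in\Sp^2$ be the points of height $\pm t$ and longitude $\theta_0$. By Proposition~\ref{prp:model}(i)--(ii) and the area formula, we can choose $(t,\theta_0)$ so that
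\begin{equation}\label{count}
\#\big(Y^1\cap S_\pm\big)+\#\big\{x\in Y^1\cap M:\theta(x)=\theta_0\big\}
+\#\big(Y^2_a\cap v^{-1}(p_\pm)\big)\le CN .
\end{equation}
By Sard's theorem, we may also assume that $S_\pm$ are smooth and transverse to the grid, that all the intersections counted in \eqref{count} are transverse, and that $\theta\ne\theta_0$ on $Y^1\cap S_\pm$ and at the vertices in $M$.
\medskip

\noindent\textit{Step 2. Capping.}
Fix $c\in\cD$. The set $(S_-\cup\Sigma\cup S_+)\cap\partial c$ is a finite family of disjoint simple closed curves. Each is contractible in $\partial c$, and $v(\partial c)$ omits $p_c$ and $q_c$. The band $\{|y_3|\le t\}$ is a deformation retract of $\Sp^2\sm\{p_c,q_c\}$, so $\theta$ has winding number zero along each curve.

We span these curves by disjoint discs in $c$ that coincide with the original surfaces near $\partial c$. Doing so in every cube turns $S_-$, $\Sigma$ and $S_+$ into disjoint closed surfaces $S'_-$, $Z$ and $S'_+$.

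The discs of $S'_\pm$ cut $c$ into balls, each of which meets $\partial c$ in one connected region. We call a ball southern, equatorial or northern according as $v_3\le-t$, $|v_3|\le t$ or $v_3\ge t$ on that region. Let $M'$ be the union of the equatorial balls. It contains $Z$ in its interior.

We define a continuous map $v'$, equal to $v$ on $Y^2$. On the discs of $S'_\pm$ we extend $v$ with values in the circle $\{y_3=\pm t\}$, which is possible because the winding numbers vanish. On the southern, equatorial and northern balls we extend with values in
\[
\{y_3\le-t\}\sm\{p_c\},\qquad\{|y_3|\le t\},\qquad\{y_3\ge t\}\sm\{q_c\},
\]
respectively. This is possible because these three sets have trivial $\pi_2$. We can arrange that $v'_3=\pm t$ only on $S'_\pm$, and that $v'=\np$ far away. Let $\theta'$ be the phase of $v'$ on $M'$.
\medskip

\noindent\textit{Step 3. The charge is unchanged.}
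Replacing $v$ by $v'$ in one cube $c$ changes the charge by the Hopf invariant of the map on $\Sp^3$ obtained by gluing $v|_c$ and $v'|_c$ along $\partial c$. Since $v'|_c$ omits $p_c$ and $q_c$, this invariant is the linking number in Proposition~\ref{prp:model}(iii), which is zero. Hence $H(v')=Q$.

After smoothing, the fibres of $v'$ over $p_\pm$ are cycles on $S'_\pm$ dual to $\theta'$. Linking numbers depend only on homology classes in these two disjoint surfaces. Therefore
\begin{equation}\label{Qlk}
Q=\lk(\lambda_-,\lambda_+)\qquad\text{for all cycles $\lambda_\pm\subset S'_\pm$ dual to $\theta'$.}
\end{equation}

\noindent\textit{Step 4. The tori of $Z$.}
The surface $Z$ is obtained from a thin neighbourhood of the graph $\Sigma\cap Y^2$ in $\Sigma$ by capping its boundary circles with discs. Each component $\nu$ of this neighbourhood is a subsurface of a torus $\Sigma_i$, so it has genus zero or one. Thus $Z$ consists of spheres and tori.

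A torus $\Sigma_i$ contains at most one $\nu$ of genus one, and then $\Sigma_i\sm\nu$ consists of discs. In that case we can isotope the curves of $K\cap\Sigma_i$ into $\nu$, so that they also lie on the corresponding torus of $Z$. There they are parallel and essential. They are dual to $\theta'$, because $\theta'=\theta$ on $Y^2$ and the graph carries the first homology of both tori. So the curves dual to $\theta'$ on the tori of $Z$ form a sublink of $K$.

Finally, $Z$ bounds a compact region $W$ with $W\cap Y^2=T\cap Y^2$. It contains $S'_-$ and misses $S'_+$.
\medskip

\noindent\textit{Step 5. The surface $F$.}
A closed curve of $S_\pm$ inside a single $2$-cell is capped on both sides, and so it produces a sphere of $S'_\pm$. This sphere bounds a ball that misses $Y^1$. Every component of $S'_\pm$ or $Z$ inside this ball is a sphere of the same kind.

We delete these spheres from $S'_\pm$. Each maximal such ball is added to $M'$ if it is surrounded by $M'$, and is removed from $M'$ otherwise. In the first case, $\theta'$ extends from the boundary sphere to the ball. We keep the names $S'_\pm$, $M'$ and $\theta'$. Spheres carry no first homology, so \eqref{Qlk} still holds. The tori of $Z$ still lie in $M'$.

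Now $S'_\pm$ meets each $2$-cell in arcs and each cube in discs. It lies in the active cubes, because it misses the coarse edges. Cutting $\cD$ along $S'_\pm$ gives a regular cell complex in which $M'$ is a subcomplex and each $1$-cell lies in at most four $2$-cells. The $1$-cells of $M'$ are segments of $Y^1\cap M$ and arcs of $S_\pm\cap Y^2_a$. By \eqref{count}, they contain at most $CN$ points where $\theta=\theta_0$.

Around each $2$-cell of $M'$, the signed count of these points is zero. We join them in pairs of opposite signs by disjoint arcs, at most $CN$ arcs in all. On the boundary of each $3$-cell of $M'$ these arcs form disjoint circles, which we span by disjoint discs. The result is an oriented surface, properly embedded in $M'$ and dual to $\theta'$. We discard its closed components and call the rest $F$. A closed oriented surface in $\Sp^3$ bounds, so discarding it does not change the intersection class with any other closed surface.

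We have $\partial F=L_--L_+$ with $L_\pm\subset S'_\pm$ dual to $\theta'$. The bound on the number of arcs gives (i). After a small perturbation making $F$ and $Z$ transverse, Step~4 gives (ii).

Set $S=S'_-$. The surface $F$ provides a homology from $L_-^F$ to $L_+$ in the complement of $L_-$. It is transverse to $S$, so $F$ and $S$ induce the same framing on $L_-$. By \eqref{Qlk},
\[
\lk(L_-,L_-^S)=\lk(L_-,L_-^F)=\lk(L_-,L_+)=Q .
\]

\noindent\textit{Step 6. The triangulation.}
In each coordinate direction, we shrink every maximal run of coarse slabs containing no active cube, between two slabs that contain one, to a single slab. This is an orientation-preserving homeomorphism of $\R^3$ that translates each active cube. Afterwards, all active cubes lie in one lattice cube of side $2^JR\le C\cE R$.

We subdivide this cube dyadically, splitting a cube whenever it strictly contains an active cube. This creates at most $C\cE\log\cE=CN$ cubes. In the active cubes we insert the subdivision $\cD$, and we add the exterior of the large cube as one more $3$-cell. We then cut along $S$, and subdivide the $2$-cells of $S$ along $L_-$.

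By \eqref{count}, we obtain a regular cell decomposition of $\Sp^3$ with at most $CN$ cells, in which $S$ and $L_-$ are subcomplexes. Each $1$-cell lies in at most four $2$-cells, and each $2$-cell in two $3$-cells. So the barycentric subdivision has at most $16$ tetrahedra per $1$-cell. This proves (iii).
\end{proof}

\section{Charge versus signature}\label{S4}

We use two classical facts about the signature.

\begin{itemize}[leftmargin=*]
\item (Gordon--Litherland \cite{GL}.) If $G$ is a connected spanning surface of an oriented link $L$, orientable or not, then $\sigma(L)+\frac12\lk(L,L^G)$ is the signature of a symmetric bilinear form on $H_1(G)$. Hence
\begin{equation}\label{GL}
|2\sigma(L)+\lk(L,L^G)|\le2b_1(G).
\end{equation}
\item (Murasugi \cite{Mur}.) An oriented band move changes the signature by at most one. Adding or removing a split unknot, or reversing all orientations, does not change it.
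\end{itemize}

\subsection{Framing versus signature}

\begin{lem}\label{lem:GL}
Let $L$ be an oriented link on a closed surface $S\subset\Sp^3$. If both are subcomplexes of a triangulation with $n$ tetrahedra, then $|2\sigma(L)+\lk(L,L^S)|\le Cn$.
\end{lem}

\begin{proof}
The link $L$ bounds a simplicial $2$-chain $G_0$ modulo $2$. We thicken the vertices to balls and the edges to tubes, and we resolve $G_0$ into an embedded surface. Outside the balls and tubes we keep the triangles of $G_0$.

An even number of triangles arrive at each tube, unless its edge belongs to $L$, in which case the number is odd. In the odd case we extend one triangle to the edge. In both cases we join the remaining triangles in consecutive pairs by rectangles.

On the boundary of each ball we now see disjoint circles. If the vertex lies on $L$, we also see one arc, which joins the two points of $L$. We cone this arc to the vertex and cap the circles by disjoint discs that miss the cone. This gives a spanning surface of $L$ made of $O(n)$ cells. After discarding closed components and joining the others by thin tubes away from $L$, we obtain a connected spanning surface $G$ with $b_1(G)\le Cn$.

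Let $V$ be the union of the balls and tubes along $L$. Both $L^G$ and $L^S$ can be drawn on $\partial V$. Where they follow triangles, they are parallel or disjoint. So we can arrange that they cross only in the discs where the other tubes are attached to $V$. In each such disc, $L^S$ runs along at most one chord, and $L^G$ along at most as many chords as there are triangles at the corresponding edge. Hence there are at most $Cn$ crossings.

Up to sign, the algebraic number of crossings is $\lk(L,L^G)-\lk(L,L^S)$. We conclude with \eqref{GL}.
\end{proof}

\subsection{The simplified link versus the carrying link}

\begin{lem}\label{lem:cob}
Let $F$ satisfy (i) and (ii) of Proposition~\ref{prp:surfaces}. Then $K$ has a sublink $K'$ with $|\sigma(L_-)-\sigma(K')|\le CN$.
\end{lem}

\begin{proof}
Consider all pairs $(F,Z)$ in which $F$ has the given boundary, has no closed components and satisfies the given lower bound on $\chi$, and $Z$ is adapted to $F$. We choose one that minimizes first the number of tori in $Z$, and then the number of curves in $F\cap Z$.
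\medskip

\noindent\textit{Step 1. No curve of $F\cap Z$ bounds a disc in $Z$.}
Otherwise we compress $F$ along an innermost such disc. This removes one curve and increases $\chi(F)$ by $2$. At most one closed component appears. Discarding it decreases $\chi$ by at most $2$ and does not change the homology class of $F\cap Z$. The new pair contradicts minimality.
\medskip

\noindent\textit{Step 2. No piece of $F$ cut along $Z$ is a disc with boundary on $Z$.}
By Step~1, the boundary of such a disc would be essential on a torus of $Z$. Compressing the torus along the disc turns it into a sphere. The disc misses $\partial F$ and the other components of $Z$, so the new surface is still adapted to $F$, with a smaller sublink. This again contradicts minimality.

Consequently, the only pieces with $\chi>0$ are discs bounded by components of $\partial F$. There are at most $CN$ of them, and the Euler characteristics of all pieces add up to $\chi(F)$. Hence every union of pieces has Euler characteristic at least $-CN$.
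\medskip

\noindent\textit{Step 3. A cobordism.}
The boundary of $F\cap W$ consists of $L_-$ and of parallel essential curves on the tori of $Z$. Whenever two adjacent curves on a torus have opposite orientations, we join them by the annulus between them, pushed slightly out of $W$. We repeat this with the remaining curves, pushing each new annulus a little further out, until the curves left on each torus are coherently oriented. Since $Z$ is adapted to $F$, they form a sublink of $K$, up to a global reversal of orientation.

Finally, we discard the components of the resulting surface that do not meet $L_-$. We are left with an embedded oriented cobordism $\Gamma\subset\Sp^3$ from $L_-$ to a sublink $K'$ of $K$. It is a union of pieces and annuli, so $\chi(\Gamma)\ge-CN$. It has at most $CN$ components, as each of them meets $L_-$.

Choose a handle decomposition of $\Gamma$ relative to $L_-$ with no $0$-handles and at most one $2$-handle in each component. It has at most $CN$ handles of index one. Since $\Gamma$ is embedded in $\Sp^3$, each $1$-handle is an oriented band move, and each $2$-handle removes a split unknot. Murasugi's inequality gives the claim.
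\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $F$, $L_-$ and $S$ be given by Proposition~\ref{prp:surfaces}. By part (iii) of that proposition and Lemma~\ref{lem:GL},
\[
|Q+2\sigma(L_-)|\le CN .
\]
By Lemma~\ref{lem:cob}, some sublink $K'$ of $K$ satisfies $|\sigma(L_-)-\sigma(K')|\le CN$. Therefore $|Q+2\sigma(K')|\le CN$, as claimed.
\end{proof}

\end{document}
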